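\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,latexsym}

\title{Infinitely many solutions of critical and supercritical\\
Lane--Emden problems in domains without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calU}{{\mathcal U}}

\begin{document}

\maketitle

\section{Introduction}

Let $\Omega$ be a smooth bounded domain in $\R^n$, $n\geq 2$. Given $p>1$ and $a>0$, consider the Dirichlet problem
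\begin{equation}
\Delta u+f(u)=0 \ \mbox{ in } \Omega, \qquad u=0 \ \mbox{ on } \del\Omega, \qquad f(u):=u_+^p-a\,u_-^p,
\label{eq:main}
\end{equation}
where $u_\pm=\max(\pm u,0)$. For $a=1$ this is the Lane--Emden problem. Solutions are always understood to be classical. The nodal domains of $u$ are the components of $\{u\neq 0\}$, and $u$ is nondegenerate if $\Delta+f'(u)$ has trivial Dirichlet kernel. For $n\geq 3$ the critical exponent is $p=\frac{n+2}{n-2}$.

\medskip

Below the critical exponent, the Lane--Emden problem has infinitely many solutions in every domain \cite{AR}. At or above it, there is no nontrivial solution in a star-shaped domain \cite{Po}, while a round annulus carries infinitely many radial ones \cite{KW}. This paper concerns the question of whether infinite multiplicity can occur in this range without the help of symmetry. To our knowledge, every smooth bounded domain for which it has been proved is invariant under a continuous group of isometries (or of conformal maps, in the critical case); see \cite{CFP}, \cite{WY}.

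In other domains only finitely many solutions have been found. At the critical exponent, nontrivial homology gives one solution \cite{BC}. Any prescribed number is obtained if the domain has a small enough hole \cite{GMP}, or a suitable large finite symmetry group \cite{CF}. Above the critical exponent, homology is not enough \cite{Pa}, but solutions have been constructed in domains with a small hole \cite{dPW}, \cite{DW}, and in thin annuli and tubes \cite{BCGP}, \cite{PPS}. The result closest to ours is due to Amadori, Gladiali and Grossi \cite{AGG}. They continue a radial nodal solution to domains near an annulus, for $p$ outside a sequence of values. The size of the allowed perturbation depends on the number of nodal domains, so this does not give infinitely many solutions in any one perturbed domain. We show here that symmetry is not needed, whatever the exponent and the dimension.

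\medskip

To state the results, call $\Omega$ a \emph{ring} if $\del\Omega$ has exactly two components $\Sigma_0$ and $\Sigma_1$. For $q\geq 2$, we say that a ring is \emph{$q$-regular} if the solution of
\begin{equation}
\dv(|\nabla\theta|^{q-2}\nabla\theta)=0 \ \mbox{ in }\Omega,\qquad \theta=0 \ \mbox{ on }\Sigma_0,\qquad \theta=1 \ \mbox{ on }\Sigma_1
\label{eq:theta}
\end{equation}
is smooth and has no critical point in $\overline\Omega$. We then write $\kappa_1,\ldots,\kappa_{n-1}$ for the principal curvatures of the level sets of $\theta$, with the sign for which $H:=\sum\kappa_i=\dv(\nabla\theta/|\nabla\theta|)$. From now on
\[
m:=\frac{2}{p-1},\qquad q:=2+2m=\frac{2(p+1)}{p-1},
\]
so that $p$ is critical exactly when $q=n$.

\begin{theorem}
Let $a=1$ and $p>1$. Let $\Omega$ be a $q$-regular ring, and assume that there is an affine function $\chi:\R\to\R$ such that
\begin{equation}
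\chi'\,|\nabla\theta|+\chi(\theta)\Big(\frac{H}{q-1}-\kappa_i\Big)>0\quad\mbox{in }\overline\Omega,\qquad i=1,\ldots,n-1.
\label{eq:cond}
\end{equation}
Then for almost every pair $0<\alpha<\beta<1$ and every sufficiently large $k$, problem (\ref{eq:main}) in the ring $\Omega_{\alpha,\beta}:=\{\alpha<\theta<\beta\}$ has a nondegenerate solution with exactly $k$ nodal domains.
\label{th:1}
\end{theorem}

Let $\calU_p$ be the set of rings satisfying these hypotheses. It contains every round annulus, of any thickness. Indeed, if $\Sigma_0$ is the inner sphere, then $\frac{H}{q-1}-\kappa_i=\frac{n-q}{(q-1)|x|}$, and we take $\chi=n-q$ if $q\neq n$ and $\chi(s)=s$ if $q=n$. It also contains a collar of any closed connected analytic hypersurface. To see this, solve the equation in (\ref{eq:theta}) with Cauchy data $\theta=0$, $\del_\nu\theta=1$, and take $\{0<\theta<\delta\}$ with $\delta$ small and $\chi(s)=s$.

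\begin{corollary}
Let $n\geq 2$ and $p>1$. The set $\calU_p$ is open in the $C^\infty$ topology, and the Lane--Emden problem has infinitely many solutions in every domain belonging to a residual subset of $\calU_p$. In particular, this holds for a generic small perturbation of any round annulus.
\label{co:1}
\end{corollary}

For large exponents we need neither (\ref{eq:cond}), nor genericity of the domain, nor oddness of $f$.

\begin{theorem}
Let $\Omega$ be a $2$-regular ring and let $a>0$. There exists $p_0$ such that, for almost every $p\geq p_0$, problem (\ref{eq:main}) has infinitely many solutions. More precisely, it has a nondegenerate solution with exactly $k$ nodal domains for every sufficiently large even $k$, and for every sufficiently large $k$ if $a=1$.
\label{th:2}
\end{theorem}

Any ring bounded by two hypersurfaces which are strictly star-shaped about the origin is $2$-regular, because $x\cdot\nabla\theta$ is then harmonic and, by Hopf's lemma, has one strict sign on $\del\Omega$. Every smooth doubly connected plane domain is also $2$-regular, by conformal mapping.

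In the plane, Theorem~\ref{th:2} bears on a second classical question, namely whether subcritical problems have infinitely many solutions when $f$ is not odd. The general theory gives three nontrivial solutions \cite{Wa}, and infinitely many for certain lower order perturbations of an odd nonlinearity \cite{BL}; see \cite{MP} for another approach. When $a\neq1$, oddness fails at leading order.

\medskip

In both theorems the exponent and the domain are fixed, and the small parameter is $1/k$. The solutions have the form
\begin{equation}
u_k=(k\,|\nabla\theta|)^m\,\big(U(k\theta)+o(1)\big),
\label{eq:shape}
\end{equation}
where $U$ is a periodic solution of $U''+f(U)=0$ and $\theta$ is the solution of (\ref{eq:theta}) for the ring in question. As a formal expansion this is a modulated wave train in the sense of Whitham \cite{Wh} and Luke \cite{Lu}, and (\ref{eq:theta}) is its modulation equation. The obstacle to finding a true solution nearby is resonance. Each of the $k$ layers is unstable under tangential oscillations, so a large number of eigenvalues of the linearized operator cross $0$ when the data are varied.

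We overcome this with the method used by Mahmoudi, Mazzeo and Pacard \cite{MMP} to construct constant mean curvature tubes around minimal submanifolds, which was itself inspired by Malchiodi and Montenegro \cite{MM}. One builds approximate solutions of arbitrarily high order, shows that the small eigenvalues move monotonically with a parameter, and counts them by Weyl's law. This gives a spectral gap of polynomial size for most values of the parameter. A similar scheme was applied to positive solutions in thin tubes in \cite{PPS}, and a single resonant layer for the planar Liouville equation was constructed in \cite{KPV}.

Two features of the present problem require new arguments. First, the wavelength $1/k$ is quantized by the boundary condition, so it cannot play the role of the radius in \cite{MMP}. We move the eigenvalues with the domain or with the exponent instead. Second, the number of layers is unbounded, and their translations produce a whole band of spectrum which reaches down to $0$. We show that the bottom of this band is governed by the linearization of (\ref{eq:theta}), in the spirit of effective mass theorems \cite{AP}. This operator takes the place of the Jacobi operator in \cite{MMP}, and it is always invertible.

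\medskip

The method gives no information about the exceptional null sets in the two theorems. Condition (\ref{eq:cond}) is used only for the monotonicity of eigenvalues, and we do not know whether it can be removed.

\medskip

The periodic profile is studied in \S 2, and the two families of problems to be considered are described in \S 3. Approximate solutions are built in \S 4. The spectral gap is established in \S 5, and the proofs are completed in \S 6.

\section{The periodic profile}

\subsection{Definition and first properties}

All nonzero solutions of $U''+f(U)=0$ are periodic, and the equation is invariant under $U\mapsto r^mU(r\,\cdot)$. Let $U\in C^3(\R)$ be the solution of minimal period $2$ with $U(0)=0$ and $U'(0)>0$. Denote its nonnegative zeros by $0=t_0<t_1<\cdots$. We call $(t_{j-1},t_j)$ the $j$-th \emph{cell} and write $\ell_j$ for its length.

In each cell $U$ is even about the midpoint, which is the only zero of $U'$ there. Moreover $U'(t_j)=(-1)^jU'(0)$ and $U''(t_j)=0$. The positive and negative arcs of $U$ are rescalings of one another, so conservation of energy gives
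\begin{equation}
\ell_1+\ell_2=2,\qquad \ell_1/\ell_2=a^{1/(p+1)}.
\label{eq:len}
\end{equation}
If $a=1$, then $U(t+1)=-U(t)$. Throughout the paper $k$ is a positive integer, assumed to be even if $a\neq 1$. Thus $t_k=k$.

Set
\[
W:=f'(U)\geq 0,\qquad L:=-\del_t^2-W.
\]
Direct differentiation gives
\begin{equation}
LU'=0,\qquad L(mU)=2U'',\qquad LY_c=0\quad\mbox{for}\quad Y_c:=mU+(t-c)\,U',\ \ c\in\R.
\label{eq:ker}
\end{equation}

\subsection{The linearized operator on a long interval}

Consider $L$ on $(0,k)$ with Dirichlet conditions. Let $\calE(\xi)=\int(\xi'^2-W\xi^2)$ be its quadratic form, and let $\Pi$ be its spectral projection for $(-\infty,0)$. Norms without a subscript are $L^2$ norms.

On a single cell we have $\calE(U)=-(p-1)\int U'^2<0$. Hence the first Dirichlet eigenvalue $-\mu_j$ of the $j$-th cell is negative. Put $\mu:=\min_j\mu_j=\min(\mu_1,\mu_2)$.

\begin{lemma}
The following hold, with a constant $C$ which is independent of $k$ and locally uniform in $p$.

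(i) $L$ has exactly $k$ eigenvalues in $(-\infty,0]$, and they all lie in $[-\max W,-\mu]$.

(ii) Let $\eta\in H^1_0(0,k)$ satisfy $\Pi\eta=0$. Let $g\in H^1_0(0,k)$ be affine on each cell, with $g(t_j)=\eta(t_j)/U'(t_j)$. Then
\[
\|g'\|^2+\|\eta-g\,U'\|^2\leq C\,\calE(\eta).
\]

(iii) If $b\in C^2([0,1])$, the commutator of $\Pi$ with multiplication by $b(t/k)$ has norm at most $C\,k^{-1}\|b\|_{C^2}$ on $L^2(0,k)$.
\label{le:1d}
\end{lemma}
{\bf Proof:} The second Dirichlet eigenvalue of a cell is positive. Otherwise Sturm's comparison theorem would give two zeros of $U'$ in that cell. Let $e_j$ be the normalized first eigenfunction of the $j$-th cell, extended by zero. Any $\xi\in H^1_0(0,k)$ can then be written uniquely as
\[
\xi=\xi^0+e+\xi^+,\qquad e=\sum_j c_j\,e_j .
\]
Here $\xi^0$ solves $L\xi^0=0$ in each cell and agrees with $\xi$ at the $t_j$, while $\xi^+$ vanishes at the $t_j$ and is orthogonal to the $e_j$. The three terms are $\calE$-orthogonal, and $\calE(\xi^+)\geq C^{-1}\|\xi^+\|^2$.

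In the $j$-th cell, with midpoint $c$, the function $\xi^0$ is a combination of $U'$ and $Y_c$. Since $U''$ vanishes at both ends, $U'$ is $\calE$-orthogonal to every $H^1$ function on the cell. Its two end values are opposite. The two end values of $Y_c$ both equal $\frac12\ell_jU'(t_j)$, and the energy of $Y_c$ on the cell is $[Y_cY_c']=(m+1)\,\ell_j\,U'(0)^2$. Therefore
\begin{equation}
\calE(\xi)=(m+1)\sum_j\frac{(\xi(t_{j-1})+\xi(t_j))^2}{\ell_j}-\sum_j\mu_j\,c_j^2+\calE(\xi^+).
\label{eq:split}
\end{equation}
Since $\xi(0)=0$, this form is positive definite on the subspace $\{e=0\}$, which has codimension $k$. On the span of the $e_j$ it is at most $-\mu\|\cdot\|^2$. The min-max principle gives (i).

\medskip

Now decompose $\eta$ in the same way. The form $\calE$ is nonnegative on $\ker\Pi$, and
\[
\calE(e-\Pi e)=\calE(e)-\calE(\Pi e)\leq\max W\,\|e\|^2.
\]
By the Cauchy--Schwarz inequality,
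\[
\mu\,\|e\|^2\leq-\calE(\eta,e)=-\calE(\eta,e-\Pi e)\leq C\,\calE(\eta)^{1/2}\,\|e\|.
\]
So $\|e\|^2\leq C\calE(\eta)$. By (\ref{eq:split}), the same bound holds for $\|\eta^+\|^2$ and for $\sum d_j^2$, where $d_j:=\eta(t_{j-1})+\eta(t_j)$. Finally, $g(t_j)-g(t_{j-1})=d_j/U'(t_j)$, and in the $j$-th cell $\eta^0-g(t_j)U'$ is the element of $\ker L$ with end values $d_j$ and $0$. Thus $|g'|+|\eta^0-gU'|\leq C|d_j|$ in this cell, and (ii) follows.

\medskip

By (i), $\Pi$ is the integral of $(2\pi i)^{-1}(z-L)^{-1}$ over a contour which is independent of $k$ and stays at distance at least $\mu/2$ from the spectrum. On this contour the resolvent is uniformly bounded from $L^2$ to $H^1_0$. Since
\[
[(z-L)^{-1},b]=(z-L)^{-1}\big(-2k^{-1}b'\,\del_t-k^{-2}b''\big)(z-L)^{-1},
\]
we obtain (iii). \hfill $\Box$

\subsection{Dependence on the exponent}

The next lemma is needed only for Theorem~\ref{th:2}. It rests on the convergence of the rescaled profile to a solution of Liouville's equation, which is familiar from the radial case \cite{Gr}.

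\begin{lemma}
If $p$ is large enough, depending only on $a$, then $\max W\leq 3p^2$ and
\[
\int_0^k(\del_pW)\,\zeta^2\geq p\,\|\zeta\|^2
\]
for all $k$ and all $\zeta$ in the range of $\Pi$.
\label{le:p}
\end{lemma}
{\bf Proof:} In this proof $o(\cdot)$ and $\calO(\cdot)$ refer to $p\to\infty$ and are uniform in $k$.

\medskip

\noindent{\bf Step 1:} In the $j$-th cell, with midpoint $c$, write
\[
U(t)=U(c)\,\big(1+z(\tau)/p\big),\qquad\tau=\omega\,(t-c),\qquad\omega^2=2W(c).
\]
Then $z''=-\frac12(1+z/p)^p$ with $z(0)=z'(0)=0$, and $W=\omega^2V_p(\tau)$, where $V_p:=\frac12(1+z/p)^{p-1}$. Integrating once gives $z'^2=\frac{p}{p+1}(1-(1+z/p)^{p+1})$. So $|z'|\leq1$, and the cell corresponds to $|\tau|<T_p$, where
\[
T_p=\sqrt{p(p+1)}\int_0^1\frac{dx}{\sqrt{1-x^{p+1}}}=\sqrt{\pi p(p+1)}\ \frac{\Gamma(1+\frac1{p+1})}{\Gamma(\frac12+\frac1{p+1})}.
\]
By this formula and (\ref{eq:len}), both $T_p/p$ and $\ell_j$ are smooth functions of $1/p$ which equal $1$ at $0$. Since $\omega=2T_p/\ell_j$ and $c=j-1+\ell_1/2$, we have
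\begin{equation}
\omega=2p+\calO(1),\qquad p\,\del_p\omega/\omega=1+o(1),\qquad \del_pc=\calO(p^{-2}).
\label{eq:om}
\end{equation}
In particular $\max W=2p^2+\calO(p)$.

As $p\to\infty$, $z$ converges in $C^2_{loc}$ to $\log\sech^2(\tau/2)$. By concavity, $z\leq C-|\tau|/2$ on the whole cell, so $(1+z/p)^{p-2}\leq Ce^{-|\tau|/4}$. Hence $V_p$, $V_p'$ and $\tau V_p'$ converge uniformly on the cell to $V$, $V'$ and $\tau V'$, where
\[
V:=\tfrac12\sech^2(\tau/2).
\]

For $-1<x\leq0$ we have $0\leq\log(1+x)-\frac{x}{1+x}\leq\frac{x^2}{1+x}$. It follows that the partial derivatives in $p$, at fixed $z$, of $(1+z/p)^p$ and $(1+z/p)^{p-1}$ are bounded by
\[
p^{-2}(z^2+|z|)(1+z/p)^{p-2}\leq Cp^{-2}e^{-|\tau|/8}.
\]
Thus $\dot z:=\del_pz$ has zero Cauchy data and satisfies $|\dot z''+V_p\dot z|\leq Cp^{-2}e^{-|\tau|/8}$. Gronwall's lemma gives $|\dot z|\leq Cp^{-2}|\tau|$, and therefore $\del_pV_p=\calO(p^{-2})$. We now differentiate $W=\omega^2V_p(\omega(t-c))$ and use (\ref{eq:om}). Uniformly on the cell,
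\begin{equation}
W=\omega^2\,(V+o(1)),\qquad \del_pW=4p\,\big(2V+\tau V'+c'\,V'+o(1)\big),
\label{eq:dW}
\end{equation}
where $c'=-p\,\omega\,\del_pc$ is a bounded constant.

\medskip

\noindent{\bf Step 2:} The P\"oschl--Teller operator $-\del_\tau^2-V$ on $\R$ has spectrum $\{-\frac14\}\cup[0,\infty)$, with normalized ground state $\psi=\frac12\sech(\tau/2)$. Let $\psi_j$ be equal to $\omega^{1/2}\psi(\tau)$ in the $j$-th cell and to $0$ elsewhere.

Choose cutoff functions with $\vartheta_1^2+\vartheta_2^2=1$ and $|\del_\tau\vartheta_i|\leq C/T_p$, such that $\vartheta_1=1$ for $|\tau|\leq T_p/2$ and $\vartheta_1=0$ near $\pm T_p$. Using $\vartheta_1\psi_j$ as a test function gives $\mu\geq p^2(1-o(1))$.

For a lower bound on $\calE$, use in each cell the identity
\[
\calE(\zeta)=\calE(\vartheta_1\zeta)+\calE(\vartheta_2\zeta)-\sum_i\|\zeta\,\del_t\vartheta_i\|^2 .
\]
The first term is estimated by the spectral theorem on $\R$, and $W=o(p^2)$ on the support of $\vartheta_2$. Summing over the cells, we find
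\[
\calE(\zeta)\geq-p^2\sum_j\langle\zeta,\psi_j\rangle^2-o(p^2)\,\|\zeta\|^2 .
\]
If $\zeta=\Pi\zeta$, then also $\calE(\zeta)\leq-\mu\|\zeta\|^2$. Comparing the two bounds gives
\[
\Big\|\zeta-\sum_j\langle\zeta,\psi_j\rangle\,\psi_j\Big\|=o(1)\,\|\zeta\|.
\]
Since $\psi^2=V/2$, we have $\int V'\psi^2=0$ and $\int(2V+\tau V')\psi^2=\frac34\int V^2=\frac12$. So (\ref{eq:dW}) yields $\int(\del_pW)\zeta^2=(2p+o(p))\|\zeta\|^2$. \hfill $\Box$

\section{Geometry of the level sets}

For a function $\Theta$ without critical points, write $\del_\Theta:=|\nabla\Theta|^{-2}\,\nabla\Theta\cdot\nabla$. On a $q$-regular ring, the linearization of (\ref{eq:theta}) is
\[
\Lambda h:=\dv\Big(|\nabla\theta|^{q-2}\big(\nabla h+(q-2)(\del_\theta h)\nabla\theta\big)\Big).
\]
This operator is symmetric and uniformly elliptic, and it has no zeroth order term. Its Dirichlet problem is therefore uniquely solvable. By the implicit function theorem and Schauder theory, $q$-regularity is an open condition on $(q,\Omega)$, and $\theta$ depends smoothly on these data.

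\subsection{Two families of problems}

We let the problem depend on a parameter $\lambda$ in a compact interval $J$, in one of two ways.

\medskip

\noindent{\bf Case I.} The exponent is fixed, $a=1$ and $\Omega\in\calU_p$. The domain is $\Omega_{\alpha(\lambda),\beta(\lambda)}$, where $0<\alpha<\beta<1$ and
\[
\del_\lambda\alpha=\chi(\alpha),\qquad\del_\lambda\beta=\chi(\beta).
\]
For this ring the solution of (\ref{eq:theta}) is $(\theta-\alpha)/(\beta-\alpha)$.

\medskip

\noindent{\bf Case II.} The domain is a fixed $2$-regular ring, and $p=\lambda\geq p_0$. We take $p_0$ so large that the ring is $q$-regular for $2\leq q\leq q(p_0)$ and Lemma~\ref{le:p} applies. We shall increase $p_0$ twice more, in a way which depends only on $\Omega$.

\medskip

Except in the next proof, $\Omega$ and $\theta$ will denote the domain and the solution of (\ref{eq:theta}) corresponding to $\lambda$. We identify $\overline\Omega$ with the fixed manifold
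\[
M:=[0,1]\times\Sigma_0
\]
by means of coordinates $(s,y)$. Here $s=\theta(x)$, and $y$ is the point where the gradient line through $x$ meets the boundary component $\Sigma_0$ of the original ring. The Euclidean metric becomes $|\nabla\theta|^{-2}ds^2+\gamma$, where $\gamma$ is the metric of the level sets, and it depends smoothly on $\lambda$. Define
\[
G_0:=|\nabla\theta|^{-2}\,\gamma^{-1},
\]
which is a positive quadratic form on $T^*_y\Sigma_0$ depending on $s$ and $\lambda$.

\begin{lemma}
In Case I, $\del_\lambda G_0\geq c\,G_0$ for some $c>0$. In Case II, $\pm\del_\lambda G_0\leq C_\Omega\,p^{-2}\,G_0$, where $C_\Omega$ depends only on $\Omega$.
\label{le:G}
\end{lemma}
{\bf Proof:} In Case II, $G_0$ is a smooth function of $q$ up to $q=2$, and $dq/dp=-4/(p-1)^2$.

In Case I, let $\bar G$ be the form associated with the original ring and its function $\theta$. There (\ref{eq:theta}) reads $(q-1)\del_s|\nabla\theta|=-H$, and $\del_s\gamma$ has eigenvalues $2\kappa_i/|\nabla\theta|$ relative to $\gamma$. So the eigenvalues of $\del_s\bar G$ relative to $\bar G$ are $\frac{2}{|\nabla\theta|}(\frac{H}{q-1}-\kappa_i)$. Now $G_0(s,y)=(\beta-\alpha)^2\,\bar G(S,y)$, where $S=\alpha+s(\beta-\alpha)$. As $\chi$ is affine, we have $\del_\lambda S=\chi(S)$ and $\del_\lambda(\beta-\alpha)=\chi'\cdot(\beta-\alpha)$. Hence
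\[
\del_\lambda G_0=(\beta-\alpha)^2\,\big(2\chi'\,\bar G+\chi\,\del_s\bar G\big)(S,y),
\]
which is positive definite by (\ref{eq:cond}). \hfill $\Box$

\subsection{Conventions}

We set $\e:=1/k$. From now on $\calO(\cdot)$ and $o(\cdot)$ refer to $\e\to0$, and for functions they refer to the supremum norm. These estimates, and the constants $c,C>0$, are uniform for $\lambda\in J$. They may depend on $J$ and on the order $N$ of approximation, which we now fix. Put
\[
d:=\tfrac{3n}{2}+2,\qquad\delta:=\min(1,p-1),
\]
and choose an integer $N$ such that
\begin{equation}
\delta\,(N-d)>d.
\label{eq:N}
\end{equation}
In Case II we take $N=3n+5$ and require $p_0>N+4$. Then $f$ is of class $C^{N+3}$ jointly in $(u,p)$.

\section{Approximate solutions of high order}

\subsection{The equation for a modulated wave}

If $u=\e^{-m}w$, the equation in (\ref{eq:main}) becomes $\e^2\Delta w+f(w)=0$. Given a phase $\Theta(x)$ without critical points, put $A:=|\nabla\Theta|^m$ and
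\[
B(\Theta):=|\nabla\Theta|^{-q}\dv(|\nabla\Theta|^{q-2}\nabla\Theta),\qquad D_\Theta h:=A^{-1}|\nabla\Theta|^{-2}\Delta(Ah).
\]
Note that $A^2=|\nabla\Theta|^{q-2}$ and $A^{p-1}=|\nabla\Theta|^2$. For any function $v(x,t)$, the chain rule gives
\begin{equation}
\e^2\Delta\big(A\,v(x,\Theta/\e)\big)=A|\nabla\Theta|^2\Big(v_{tt}+\e\,(2\del_\Theta v_t+B(\Theta)v_t)+\e^2D_\Theta v\Big).
\label{eq:chain}
\end{equation}
On the right, $\del_\Theta$ and $D_\Theta$ act on $x$ at fixed $t$, and the result is evaluated at $t=\Theta/\e$. Thus the function
\begin{equation}
w:=A\,v(x,\Theta/\e)
\label{eq:w}
\end{equation}
satisfies $\e^2\Delta w+f(w)=A|\nabla\Theta|^2\,\calF$, where
\[
\calF:=v_{tt}+f(v)+\e\,(2\del_\Theta v_t+B(\Theta)v_t)+\e^2D_\Theta v .
\]

Let $X_0$ be the space of continuous $2$-periodic functions $b(t)$, with the additional requirement $b(t+1)=-b(t)$ when $a=1$. Let $X_2:=\{b\in X_0\cap C^2:\ b(0)=0\}$. The function $Y_c$ in (\ref{eq:ker}) is not periodic, and $U'(0)\neq0$. By the Fredholm alternative, $L$ is therefore an isomorphism from $X_2$ onto $\{b\in X_0:\int_0^2b\,U'=0\}$.

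In Case I the function $f$ may be only $C^1$. However, the elements of $X_2$ then vanish at all zeros of $U$, so $b\mapsto b/U$ is bounded from $X_2$ to the bounded continuous functions. For $v$ near $U$ in $X_2$ we have
\[
f(v)=f(U)\,(v/U)^p,\qquad f'(v)=W\,(v/U)^{p-1},
\]
and these expressions depend smoothly on $v\in X_2$ in the supremum norm. In Case II they are of class $C^{N+2}$ in $(v,p)$. This justifies the Taylor expansions below.

\subsection{Solving to order $N$}

\begin{proposition}
There exist $\theta_j\in C^\infty(M)$, vanishing on $\del M$, and $v_j\in C^\infty(M;X_2)$, all independent of $\e$ and of class $C^1$ in $\lambda$, with the following property. If
\[
\Theta=\theta+\sum_{j=2}^{N-1}\e^j\,\theta_j,\qquad v=U+\sum_{j=2}^{N}\e^j\,v_j,
\]
then the function (\ref{eq:w}) vanishes on $\del\Omega$ and satisfies $\e^2\Delta w+f(w)=\calO(\e^{N+1})$. Moreover $Lv_2=(D_\theta1)\,U$.
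\label{pr:app}
\end{proposition}
{\bf Proof:} Expand $\calF$ in powers of $\e$, treating $x$ and $t$ as independent variables. The coefficient of $\e^0$ is $U''+f(U)=0$, and that of $\e$ is $B(\theta)U'=0$. For $2\leq j\leq N$, the coefficient of $\e^j$ is
\[
-Lv_j+|\nabla\theta|^{-q}(\Lambda\theta_{j-1})\,U'+R_j .
\]
Here $\theta_1:=0$, and $R_j\in C^\infty(M;X_0)$ involves only the $v_i$ with $i\leq j-1$ and the $\theta_i$ with $i\leq j-2$.

The term $R_2=(D_\theta1)U$ is orthogonal to $U'$, so we can solve for $v_2$. For $j\geq3$ we first solve
\[
\Lambda\theta_{j-1}=-|\nabla\theta|^q\,\frac{\int_0^2R_j\,U'\,dt}{\int_0^2U'^2\,dt},\qquad\theta_{j-1}=0\ \mbox{ on }\del\Omega,
\]
and then obtain $v_j$ by inverting $L$. These operations preserve smoothness in $x$ and $C^1$ dependence on $\lambda$. Taylor's formula now gives $\calF=\calO(\e^{N+1})$. On $\del\Omega$ the variable $t=\Theta/\e$ equals $0$ or $k$, and $v$ vanishes at these values. \hfill $\Box$

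\subsection{Slow variations of the phase}

From now on $\Theta$, $A$, $v$ and $w$ are those of Proposition~\ref{pr:app}, and
\[
\calL:=\e^2\Delta+f'(w)=\e^2\Delta+|\nabla\Theta|^2f'(v).
\]
The following test functions show how $\Lambda$ enters the spectral problem for $\calL$.

\begin{lemma}
For $h\in C_c^\infty(\Omega)$, set $\zeta_h:=h\,(U'+\e^2\del_tv_2)+\e\,m\,(\del_\Theta h)\,U$, evaluated at $t=\Theta/\e$. Then
\[
\calL(A\zeta_h)=\e^2A\,|\nabla\Theta|^2\,\Big(|\nabla\theta|^{-q}(\Lambda h)\,U'+\calO(\e)\Big).
\]
\label{le:test}
\end{lemma}
{\bf Proof:} We have $B(\Theta)=\calO(\e^2)$ and $f'(v)=W+\e^2W_2+\calO(\e^3)$, where $W_2=(p-1)Wv_2/U$ is continuous. Away from the zeros of $U$,
\[
\del_t(Wv_2)=W\del_tv_2+W_2U'.
\]
The right side is continuous, so this holds everywhere. We may therefore differentiate the equation for $v_2$, and we find that $v_2$ is $C^3$ in $t$, with
\[
-L\,\del_tv_2+W_2\,U'=-(D_\theta1)\,U'.
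\]
Now apply (\ref{eq:chain}) to $\zeta_h$ and divide by $A|\nabla\Theta|^2$. The leading term is $-h\,LU'=0$. The next one is $\e\,(\del_\Theta h)(2U''-mLU)$, which vanishes by (\ref{eq:ker}). What remains is
\[
\e^2\big(2m\,\del_\theta^2h+D_\theta h-h\,D_\theta1\big)\,U'+\calO(\e^3).
\]
We have $D_\theta h-hD_\theta1=|\nabla\theta|^{-q}\dv(|\nabla\theta|^{q-2}\nabla h)$. By (\ref{eq:theta}) we also have $\del_\theta^2h=|\nabla\theta|^{-q}\dv(|\nabla\theta|^{q-2}(\del_\theta h)\nabla\theta)$. Since $2m=q-2$, the expression in parentheses equals $|\nabla\theta|^{-q}\Lambda h$. \hfill $\Box$

\section{The spectrum of the linearized operators near $0$}

We first put $\calL$ in a form in which the fast variable does not depend on $\lambda$. Redefine the coordinates $(s,y)$ so that $s=\Theta$ and $y$ is constant along the gradient lines of $\Theta$, leaving $y$ unchanged on $\{s=0\}$. This change of coordinates is a diffeomorphism of $M$. It is smooth in $(\e,x)$, of class $C^1$ in $\lambda$, and equal to the identity when $\e=0$.

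Fix a Riemannian metric on $\Sigma_0$, with measure $dy$. Define $\rho>0$ and $G$ by
\[
|\nabla\Theta|^2\,dx=\rho^2\,ds\,dy,\qquad|\nabla\phi|^2=|\nabla\Theta|^2\big(\phi_s^2+G(d_y\phi,d_y\phi)\big).
\]
All derivatives of $\rho$, $\rho^{-1}$ and $G$ in $(s,y)$ are bounded, together with their first derivatives in $\lambda$. In addition $G-G_0$ and $\del_\lambda(G-G_0)$ are $\calO(\e)$. Set
\begin{equation}
\LL\,\xi:=-\e^{-2}\rho\,|\nabla\Theta|^{-2}\calL(\xi/\rho)=-\xi_{ss}-\e^{-2}W(s/\e)\,\xi-\dv_y(G\,d_y\xi)+P\,\xi,
\label{eq:LL}
\end{equation}
where
\[
P=\rho^{-1}\big(\rho_{ss}+\dv_y(G\,d_y\rho)\big)-\e^{-2}\big(f'(v)-W\big).
\]
The expansion of $v$ has no term of order $\e$, and $t=s/\e$ is independent of $\lambda$. Hence both $P$ and $\del_\lambda P$ are $\calO(1)$.

With Dirichlet conditions, $\LL$ is self-adjoint on $L^2(M,ds\,dy)$. Its quadratic form is
\[
\calQ_\lambda(\xi)=\calE_\e(\xi)+\int_M\big(G(d_y\xi,d_y\xi)+P\xi^2\big),\qquad\calE_\e(\xi):=\int_M\big(\xi_s^2-\e^{-2}W\xi^2\big).
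\]
The functions $U$, $U'$, $U''$ and $W$ are always evaluated at $t=s/\e$. We let the projection $\Pi$ of \S 2.2 act in this variable for each $y$. It preserves $H^1_0(M)$ and commutes with $d_y$.

\subsection{Eigenfunctions with small eigenvalues}

\begin{lemma}
Suppose that $\LL\xi=\sigma\xi$, with $\|\xi\|=1$ and $|\sigma|\leq\e$. Then $\|\xi-\Pi\xi\|=o(1)$, and
\begin{equation}
\mu-o(1)\leq\e^2\int_MG(d_y\xi,d_y\xi)\leq\max W+o(1).
\label{eq:tang}
\end{equation}
\label{le:loc}
\end{lemma}
{\bf Proof:} The upper bound in (\ref{eq:tang}) follows from $\calQ_\lambda(\xi)=\sigma$. Put $\eta:=\xi-\Pi\xi$.

\medskip

\noindent{\bf Step 1:} We bound the energy of $\eta$. Testing the equation with $\eta$ gives
\[
\calE_\e(\eta)+\int_MG(d_y\eta,d_y\eta)=-\int_MG(\Pi\,d_y\xi,d_y\eta)+\int_M(\sigma-P)\,\xi\,\eta .
\]
Since $\Pi\,d_y\eta=0$, the first integral on the right equals $\langle[G,\Pi]\,d_y\xi,d_y\eta\rangle$. By Lemma~\ref{le:1d}(iii) and the upper bound in (\ref{eq:tang}), its absolute value is at most $C\e\|d_y\xi\|\,\|d_y\eta\|\leq C\|d_y\eta\|$. As $\calE_\e(\eta)\geq0$, we conclude that
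\begin{equation}
\calE_\e(\eta)+\|d_y\eta\|^2\leq C.
\label{eq:eta}
\end{equation}
Apply Lemma~\ref{le:1d}(ii) for almost every $y$ and rescale. This produces a function $g_\e$, vanishing at $s=0$ and $s=1$, with
\begin{equation}
\|\del_sg_\e\|\leq C,\qquad\|\eta-g_\e U'\|\leq C\e.
\label{eq:g}
\end{equation}

\noindent{\bf Step 2:} Take any sequence of such eigenfunctions with $\e\to0$. It is enough to show that $\eta\to0$ along a subsequence. We may assume that $\lambda$ converges, and that $g_\e\rightharpoonup g$ in $H^1_0((0,1);L^2(\Sigma_0))$.

Let $\pi_l$ be the projection onto the first $l$ eigenfunctions of the Laplacian of $\Sigma_0$. For each $l$, Rellich's theorem shows that $\pi_lg_\e\to\pi_lg$ in $L^2(M)$. By (\ref{eq:eta}), $\|\eta-\pi_l\eta\|$ tends to $0$ as $l\to\infty$, uniformly in $\e$. Together with (\ref{eq:g}), these facts give
\begin{equation}
\|\eta-g\,U'\|\longrightarrow0.
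\label{eq:conv}
\end{equation}
Consequently $U'\eta\rightharpoonup c_*\,g$, where $c_*>0$ is the mean value of $U'^2$ for the limiting parameter. Since $d_y(U'\eta)$ is bounded in $L^2$, it follows that $g\in H^1_0(M)$.

\medskip

\noindent{\bf Step 3:} We show that $g=0$. Let $h$ be smooth and compactly supported in the interior of $M$, and put $\xi_h:=\rho A\zeta_h$. This function is bounded, and by Lemma~\ref{le:test}
\[
\LL\,\xi_h=-F\,U'+o(1),\qquad F:=\rho_0\,A_0\,|\nabla\theta|^{-q}\,\Lambda h.
\]
Here $\rho_0$, $A_0$, $\theta$ and $\Lambda$ are taken at $\e=0$ and at the limiting value of $\lambda$.

We have $(\e^2\del_s^2+W)(FU')=2\e F_sU''+\e^2F_{ss}U'$, so $\|\Pi(FU')\|\leq C\e$ by Lemma~\ref{le:1d}(i). Using (\ref{eq:conv}), we get
\[
\sigma\,\langle\xi,\xi_h\rangle=\langle\xi,\LL\xi_h\rangle=-\langle\eta,FU'\rangle+o(1)=-c_*\int_Mg\,F\,ds\,dy+o(1).
\]
The left side tends to $0$. Since $ds\,dy=\rho_0^{-2}|\nabla\theta|^2dx$ in the limit, this means that
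\[
\int_\Omega\frac{g}{\rho_0A_0}\,\Lambda h\,dx=0\qquad\mbox{for all }h\in C_c^\infty(\Omega).
\]
Thus $g/(\rho_0A_0)\in H^1_0(\Omega)$ lies in the kernel of $\Lambda$. So $g=0$, and $\eta\to0$ by (\ref{eq:conv}).

\medskip

Finally, Lemma~\ref{le:1d}(i) and (\ref{eq:eta}) give $\calE_\e(\xi)=\calE_\e(\Pi\xi)+\calE_\e(\eta)\leq-\mu\,\e^{-2}\|\Pi\xi\|^2+C$. Inserting this in $\calQ_\lambda(\xi)=\sigma$ proves the lower bound in (\ref{eq:tang}). \hfill $\Box$

\subsection{Motion of the small eigenvalues}

Let $\sigma_1(\lambda)\leq\sigma_2(\lambda)\leq\cdots$ be the eigenvalues of $\LL$. For fixed $\e$, the forms $\calQ_\lambda$ are a $C^1$ family of bounded forms on $H^1_0(M)$. By the min-max principle, each $\sigma_i$ is Lipschitz on $J$.

\begin{lemma}
Let $\e$ be small. At every point where $\sigma_i$ is differentiable and $|\sigma_i|\leq\e$, we have
\[
\del_\lambda\sigma_i\geq c\,\e^{-2}\quad\mbox{in Case I},\qquad\del_\lambda\sigma_i\leq-\e^{-2}\quad\mbox{in Case II}.
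\]
\label{le:mono}
\end{lemma}
{\bf Proof:} Take $\lambda'\to\lambda$, and normalized eigenfunctions $\xi'$ for $\sigma_i(\lambda')$. Along a subsequence they converge, weakly in $H^1_0$ and strongly in $L^2$, to a normalized eigenfunction $\xi$ for $\sigma_i(\lambda)$. From the identity
\[
(\sigma_i(\lambda')-\sigma_i(\lambda))\,\langle\xi',\xi\rangle=(\calQ_{\lambda'}-\calQ_\lambda)(\xi',\xi)
\]
we obtain $\del_\lambda\sigma_i=(\del_\lambda\calQ_\lambda)(\xi)$. In other words,
\[
\e^2\,\del_\lambda\sigma_i=-\int_M(\del_\lambda W)\,\xi^2+\e^2\int_M(\del_\lambda G)(d_y\xi,d_y\xi)+\calO(\e^2).
\]
In Case I, $W$ does not depend on $\lambda$, and the claim follows from Lemma~\ref{le:G} and (\ref{eq:tang}).

In Case II, Lemma~\ref{le:loc} allows us to replace $\xi$ by $\Pi\xi$ in the first integral, with an error $o(1)$. Lemma~\ref{le:p}, Lemma~\ref{le:G} and (\ref{eq:tang}) then give
\[
\e^2\,\del_\lambda\sigma_i\leq-p+3\,C_\Omega+o(1).
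\]
We make our final choice of $p_0$ so that $p_0\geq3C_\Omega+2$, and the claim follows. \hfill $\Box$

\subsection{A spectral gap for almost every parameter}

\begin{proposition}
For almost every $\lambda\in J$ there exists $k_0$ such that, for all $k\geq k_0$, the operator $\LL$ has no eigenvalue in $[-\e^n,\e^n]$.
\label{pr:gap}
\end{proposition}
{\bf Proof:} We have $\calQ_\lambda(\xi)\geq c\|\xi\|_{H^1}^2-C\e^{-2}\|\xi\|^2$. Weyl's law on the fixed manifold $M$ therefore gives $\sigma_i\geq c\,i^{2/n}-C\e^{-2}$ throughout $J$. So at most $C\e^{-n}$ of the functions $\sigma_i$ ever enter $[-\e^n,\e^n]$.

By Lemma~\ref{le:mono}, each of them can move through $(-\e,\e)$ in one direction only, and with speed at least $c\,\e^{-2}$. Hence $\{\lambda:|\sigma_i(\lambda)|\leq\e^n\}$ is an interval of length at most $C\e^{n+2}$. The set of $\lambda$ for which the conclusion fails at a given large $k$ thus has measure at most $C\e^2=Ck^{-2}$. These measures are summable, and the Borel--Cantelli lemma completes the proof. \hfill $\Box$

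\section{Existence of solutions with many nodal domains}

Fix $\lambda$ as in Proposition~\ref{pr:gap}, and let $k$ be large. We first turn the spectral gap into a pointwise estimate.

\begin{lemma}
For every $F\in C(\overline\Omega)$, the problem $\calL\phi=F$ has a unique solution $\phi\in H^1_0(\Omega)$, and
\[
\|\phi\|_\infty+\e\,\|\nabla\phi\|_\infty\leq C\,\e^{-d}\,\|F\|_\infty .
\]
\label{le:sup}
\end{lemma}
{\bf Proof:} By (\ref{eq:LL}) and Proposition~\ref{pr:gap}, $\calL$ is invertible and $\|\phi\|\leq C\e^{-n-2}\|F\|$. In the variable $x/\e$, the operator $\calL$ is the Laplacian plus a uniformly bounded potential, and the boundary is uniformly smooth. The interior and boundary $W^{2,r}$ estimates on unit balls, with $r>n$, give
\[
\|\phi\|_\infty+\e\,\|\nabla\phi\|_\infty\leq C\big(\|F\|_\infty+\e^{-n/2}\|\phi\|\big).
\]
This proves the lemma, since $d=\frac{3n}2+2$. \hfill $\Box$

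\begin{proposition}
For almost every $\lambda\in J$ and all large $k$, problem (\ref{eq:main}) has a nondegenerate solution of the form (\ref{eq:shape}). It has exactly $k$ nodal domains, and its gradient does not vanish at any of its zeros in $\overline\Omega$.
\label{pr:ex}
\end{proposition}
{\bf Proof:} The function $u=\e^{-m}(w+\phi)$ solves (\ref{eq:main}) if $\phi$ is a fixed point of
\[
{\mathcal N}(\phi):=-\calL^{-1}\Big(\big(\e^2\Delta w+f(w)\big)+\big(f(w+\phi)-f(w)-f'(w)\phi\big)\Big).
\]
Consider the ball $\|\phi\|_\infty\leq\e^{N-d}$ in $C(\overline\Omega)$. Proposition~\ref{pr:app} and Lemma~\ref{le:sup} give $\|{\mathcal N}(0)\|_\infty\leq C\e^{N+1-d}$. The function $w$ is uniformly bounded, and $f'$ is locally H\"older continuous with exponent $\delta$. So the Lipschitz constant of ${\mathcal N}$ on this ball is at most $C\e^{\delta(N-d)-d}$, which tends to $0$ by (\ref{eq:N}). For large $k$, therefore, ${\mathcal N}$ is a contraction of the ball. Its fixed point satisfies
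\[
\|\phi\|_\infty+\e\,\|\nabla\phi\|_\infty\leq\e^{N-d},
\]
and $u$ is a classical solution by Schauder theory.

The same estimate shows that $\calL^{-1}\circ(f'(w+\phi)-f'(w))$ has norm less than $1$ on $C(\overline\Omega)$. Hence $u$ is nondegenerate. Since $\Theta=\theta+\calO(\e^2)$, it has the form (\ref{eq:shape}).

Along each line $y=\mbox{const}$, regard $(w+\phi)/A$ as a function of $t\in[0,k]$. It vanishes at both ends, and it differs from $U$ by $o(1)$ in $C^1$. The zeros of $U$ are simple, so this function has exactly one zero near each $t_j$ and no others, and these zeros are simple. The interior zero set of $u$ thus consists of $k-1$ disjoint graphs over the connected manifold $\Sigma_0$. They divide $\Omega$ into $k$ nodal domains. \hfill $\Box$

\medskip

\noindent{\bf Proof of Theorem~\ref{th:2}:} The number $p_0$ does not depend on $J$. Apply Proposition~\ref{pr:ex}, in Case II, to countably many compact intervals covering $[p_0,\infty)$. \hfill $\Box$

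\medskip

\noindent{\bf Proof of Theorem~\ref{th:1}:} A nondegenerate solution persists under small smooth perturbations of the domain, remains nondegenerate, and varies continuously in $C^1$. This follows by pulling the problem back to the unperturbed domain and applying the implicit function theorem in $W^{2,r}\cap W_0^{1,r}$, $r>n$.

Let $S_k$ be the set of pairs $(\alpha,\beta)$ for which $\Omega_{\alpha,\beta}$ carries a nondegenerate solution with exactly $k$ nodal domains and with nonzero gradient on its zero set. By the previous remark $S_k$ is open. So the set $Z$ of pairs which fail to lie in $S_k$ for infinitely many $k$ is a Borel set.

By Proposition~\ref{pr:ex}, in Case I, $Z$ meets each orbit of the vector field $(\chi(\alpha),\chi(\beta))$ in a null set. This vector field has no zero in $\{\alpha<\beta\}$, because $\chi$ is affine and not identically zero. Fubini's theorem in flow boxes shows that $Z$ has measure zero. \hfill $\Box$

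\medskip

\noindent{\bf Proof of Corollary~\ref{co:1}:} We saw in \S 3 that $q$-regularity is an open condition and that $\theta$ depends continuously on the domain. The inequality (\ref{eq:cond}) is strict, so $\calU_p$ is open. Writing nearby boundaries as normal graphs identifies $\calU_p$ locally with an open subset of a Fr\'echet space, so it is a Baire space.

Let $\calU_{p,j}$ be the set of rings in $\calU_p$ which carry at least $j$ distinct nondegenerate solutions. It is open, by persistence. It is dense by Theorem~\ref{th:1}, since $\Omega_{\alpha,\beta}\to\Omega$ smoothly as $(\alpha,\beta)\to(0,1)$. The intersection $\bigcap_j\calU_{p,j}$ is therefore residual, and each of its elements carries infinitely many solutions. \hfill $\Box$

\end{document}
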